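\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\K{\mathbb K}
\def\P{\mathbb P}
\def\Qb{\overline{\mathbb Q}}
\def\cA{\mathscr A}
\def\cB{\mathscr B}
\def\cN{\mathscr N}
\def\cR{\mathscr R}
\def\cS{\mathscr S}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[The exact order of sparsity]{The exact order of sparsity of squares and other polynomial values among linear combinations of powers}
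\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Squares, sparse representations, Runge's method, product theorem}
\subjclass[2020]{11D61, 11A63, 11J25}

\begin{abstract}
Fix integers $g\ge 2$ and $c_1,\ldots,c_m$. We prove that only $O((\log N)^s)$ positive integers $n\le N$ admit a representation
$$n^2=c_1g^{k_1}+\dots+c_mg^{k_m},$$
where $s$ is the largest integer with $s(s+1)/2\le m$. This exponent is optimal for every $m$ and $g$. The exponent obtained by Ghioca, Ostafe, Saleh and Shparlinski is larger than $m-0.52$. We also find the optimal exponent for polynomials of any given degree in place of $n^2$, and give an asymptotic formula. These results rest on a complete description of the solutions: for any number of terms, they all come from finitely many polynomial identities.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Set-up}
The dynamical Mordell--Lang problem in positive characteristic leads to equations of the shape
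\begin{equation}\label{eq:Q}
Q(n)=\sum_{i=1}^m c_i\lambda^{k_i},\qquad k_1,\ldots,k_m\in\Z,
\end{equation}
where the polynomial $Q$, the coefficients $c_i$ and the base $\lambda$ are given; see~\cite{CGSZ,GOSS1}. Ghioca and Scanlon asked for a description of the solutions when $\lambda$ is a prime (see~\cite[Section~1.2]{FMZ}).

Ghioca, Ostafe, Saleh and Shparlinski~\cite{GOSS2} showed that, for non-constant $Q$, the equation~\eqref{eq:Q} is solvable for $O((\log N)^m)$ integers $1\le n\le N$, even if a bounded error is allowed. For the equation
\begin{equation}\label{eq:sq}
n^2=\sum_{i=1}^m c_i g^{k_i},
\end{equation}
with integers $c_i$, $g\ge2$ and $m\ge3$, they used the square sieve to reduce this to
\begin{equation}\label{eq:old}
(\log N)^{m-\gamma_m+o(1)},\qquad \gamma_3=\frac{677}{1969},\quad \gamma_m=\frac{677m}{1323m+1354}\ \ (m\ge4).
\end{equation}
They also pointed out that the numbers $n=g^{h_1}+\dots+g^{h_s}$ with $s(s+1)/2\le m$ rule out any exponent below $s$. We know of no later improvement of~\eqref{eq:old} for general $m$.

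Descriptions of the solutions have been available for few terms, or under restrictions on the exponents. The method of Corvaja and Zannier~\cite{CZ05}, based on the Subspace Theorem, needs one term to exceed the others by a fixed power; see also Wang and Xiao~\cite{WX}. Perfect powers with four non-zero binary digits are treated in~\cite{BBM,CZ13}, some four-term equations in other bases in~\cite{DNR}, and squares with five non-zero binary digits are studied in~\cite{AJKKPS}.

Here we allow any number of terms and impose no restriction on the exponents. In particular, we show that the lower bound of~\cite{GOSS2} gives the true exponent.

\subsection{Notation}
We write $U\ll V$, $V\gg U$ or $U=O(V)$ if $|U|\le cV$ for some constant $c$, which may depend on all the fixed data. The letters $n$ and $N$ denote positive integers, with $N\ge 2$.

For a vector $u$ we put $|u|=\sum_j|u_j|$ and $\lambda^u=(\lambda^{u_1},\lambda^{u_2},\ldots)$, while for a tuple of variables $T$ we put $T^u=\prod_j T_j^{u_j}$. If $A$ is a matrix with rows $A_1,\ldots,A_m$, then $T^A=(T^{A_1},\ldots,T^{A_m})$. Tuples are multiplied coordinatewise. The support $\supp P$ of a Laurent polynomial $P$ is the set of exponents of its terms, and its convex hull is the Newton polytope of $P$.

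For a place $v$ of a number field $\K$, let $|\cdot|_v$ be the absolute value extending the usual one on $\Q_v$, and let $d_v=[\K_v:\Q_v]/[\K:\Q]$. For a vector or a polynomial $P$, let $|P|_v$ be the largest absolute value of its coefficients. We use the affine height
$$h(P)=\sum_v d_v\log\max\{1,|P|_v\}.$$
If $\lambda\in\K^*$ is not a root of unity, then
\begin{equation}\label{eq:hl}
h(\lambda)=\sum_{|\lambda|_v\ge 1}d_v\log|\lambda|_v=-\sum_{|\lambda|_v<1}d_v\log|\lambda|_v>0.
\end{equation}

\subsection{New results}
For $m,d\ge1$, let $s(m,d)$ be the largest integer $s$ with
$$\binom{s+d-1}{d}\le m.$$
Thus $s(m,1)=m$ and $s(m,2)=\lfloor(\sqrt{8m+1}-1)/2\rfloor<\sqrt{2m}$.

\begin{theorem}\label{thm:bound}
Let $Q\in\C[X]$ have degree $d\ge1$, and let $c_1,\ldots,c_m\in\C$ and $\lambda\in\C^*$. Then
$$\#\{n\le N:\ \text{\eqref{eq:Q} is solvable}\}\ll(\log N)^{s(m,d)}.$$
Conversely, for any integers $m,d\ge 1$ and $g\ge2$ there are positive integers $c_1,\ldots,c_m$ such that, for $Q=X^d$, $\lambda=g$ and large $N$, the left hand side is $\gg(\log N)^{s(m,d)}$.
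\end{theorem}

For instance, for $m=3,5,44$ the exponents in~\eqref{eq:old} are about $2.66$, $4.58$ and $43.5$. Theorem~\ref{thm:bound} replaces them by $2$, $2$ and $8$.

For rational data we obtain an asymptotic formula, which also covers the inequality
\begin{equation}\label{eq:ineq}
\Bigl|Q(n)-\sum_{i=1}^m c_ig^{k_i}\Bigr|\le B,\qquad k_1,\ldots,k_m\in\Z.
\end{equation}

\begin{theorem}\label{thm:asym}
Let $Q\in\Q[X]$ have degree $d\ge1$, let $c_1,\ldots,c_m\in\Q$ and $B\ge0$, and let $g\ge2$ be an integer. If~\eqref{eq:ineq} is solvable for at least one $n$, then there are $\kappa>0$ and an integer $0\le\rho\le s(m,d)$ such that
$$\#\{n\le N:\ \text{\eqref{eq:ineq} is solvable}\}=\kappa(\log N)^\rho+O\bigl((\log N)^{\rho-1}\bigr).$$
\end{theorem}

For digital expansions the exponent is always the largest possible one.

\begin{cor}\label{cor:digits}
Fix integers $g\ge2$ and $m\ge1$, and put $s=s(m,2)$. The number of squares $n^2<g^K$ having at most $m$ non-zero digits in base $g$ equals $\kappa K^s+O(K^{s-1})$ for some $\kappa>0$. Moreover, each such $n$ is a sum of $O(1)$ terms $\pm g^k$ with $k\ge0$.
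\end{cor}

The last assertion is an analogue for integers of the Erd\H os--R\'enyi conjecture on squares of polynomials, proved by Schinzel~\cite{Schi}.

All of the above is deduced from the following description of solutions. Applied to~\eqref{eq:Q} with algebraic data, it answers the question of Ghioca and Scanlon, although not effectively.

\begin{theorem}\label{thm:struct}
Let $\F$ be a number field, let $\lambda\in\F^*$ not be a root of unity, and let $f\in\F[X_1^{\pm1},\ldots,X_m^{\pm1}][Y]$ be monic in $Y$. Then the set of $(k,y)\in\Z^m\times\F$ with $f(\lambda^k,y)=0$ is a finite union of families
\begin{equation}\label{eq:family}
\bigl\{\bigl(a+Ab,\,P(\lambda^b)\bigr):\ b\in\Z^\ell\bigr\},
\end{equation}
where $\ell\ge0$, $a\in\Z^m$, $A$ is an integer $m\times\ell$ matrix, and $P$ is a Laurent polynomial in $\ell$ variables over $\F$ satisfying the identity
\begin{equation}\label{eq:identity}
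f\bigl(\lambda^aT^A,P(T)\bigr)=0.
\end{equation}
\end{theorem}

For $m=1$, results of this kind go back to D\`ebes~\cite{Deb}. The counterpart of Theorem~\ref{thm:struct} over function fields, with $\lambda$ an indeterminate, is due to Fuchs, Mantova and Zannier~\cite{FMZ}.

We sort the exponents according to their orders of magnitude, as is done for polynomials in~\cite{FMZ,Zan}. At each order of magnitude, whatever comes from the smaller ones has negligible height and can be absorbed into the coefficients. For~\eqref{eq:sq} this amounts to writing the right hand side as a product of factors, each of which lives on one scale. We can then work on a \emph{product} of varieties, where we combine Runge's method, in the spirit of Sprind\v zuk, Bombieri~\cite{Bom} and Levin~\cite{Lev}, with the product theorem of Faltings~\cite{Fal}. For two scales and four terms, a similar role is played by explicit Pad\'e approximations in~\cite{CZ13}.

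\section{Exponents on separated scales}

In Sections~2--5 we fix a non-zero algebraic number $\lambda$ which is not a root of unity. We consider sequences indexed by $\nu=1,2,\ldots$ and usually suppress the index. Limits and the symbol $o(\cdot)$ refer to $\nu\to\infty$, and implied constants do not depend on $\nu$.

\subsection{Scaled sequences}
A sequence $b=b(\nu)\in\Z^\ell$ is called \emph{scaled} if its coordinates are split into non-empty blocks $b_i\in\Z^{\ell_i}$, $i=1,\ldots,r$, and there are positive numbers $L_i=L_i(\nu)$ such that, with $L_0=1$,
$$L_i/L_{i-1}\to\infty,\qquad b_i/L_i\to\theta_i,\qquad i=1,\ldots,r,$$
where the coordinates of each vector $\theta_i$ are positive and linearly independent over $\Q$. We allow $r=0$. We put $t=\lambda^b$, and we split $t$, the variables $T$ and exponent vectors $u\in\Z^\ell$ into the corresponding blocks $t_i$, $T_i$ and $u_i$.

\begin{lemma}\label{lem:scales}
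Every sequence $k\in\Z^m$ has a subsequence of the form $k=a+Ab$, where $a\in\Z^m$ and the integer matrix $A$ are fixed, and $b$ is scaled with $L_r\ll 1+|k|$.
\end{lemma}

\begin{proof}
We use induction on $m$. If there is a constant subsequence, take $r=0$. Otherwise we may assume that $L=|k|\to\infty$ and $k/L\to\theta\ne0$. The integer vectors orthogonal to $\theta$ form a direct summand of $\Z^m$. Hence, after a unimodular change of coordinates, $\theta=(0,\theta')$, where the coordinates of $\theta'$ are positive and linearly independent over $\Q$. Accordingly $k=(k'',k')$ with $|k''|=o(L)$. Apply the induction hypothesis to $k''$, and append $k'$ as the last block, with scale $L$.
\end{proof}

\subsection{Non-vanishing}
The next lemma is a version of the gap principle of Lenstra~\cite{Len}.

\begin{lemma}\label{lem:nonzero}
Let $b$ be scaled.
\begin{itemize}
\item[(i)] If $R\in\Qb[T_i]$ is a sequence of non-zero polynomials of bounded degree with $h(R)=o(L_i)$, then $R(t_i)\ne0$ for large $\nu$.
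\item[(ii)] If $R$ is a fixed non-zero Laurent polynomial in $T$ over $\Qb$, then $R(t)\ne0$ for large $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\sum_{j=0}^q\beta_j\lambda^{k_j}=0$, where $\beta_0\ne0$ and $k_j\ge k_0+\Delta$ for $j\ge1$, with $\Delta>0$. If $|\lambda|_v<1$, then $|\beta_0|_v\le|\beta|_v|\lambda|_v^\Delta$, up to a factor $q$ for archimedean $v$. At the other places $|\beta_0|_v\le|\beta|_v$. The product formula and~\eqref{eq:hl} give
$$\Delta h(\lambda)\le h(\beta)+\log q.$$
By the linear independence of the coordinates of the $\theta_i$, the exponents $\langle u,b\rangle$, $u\in\supp R$, differ pairwise by $\gg L_i$ in case~(i), and by amounts tending to infinity in case~(ii). Both assertions follow.
\end{proof}

\subsection{A zero estimate}
We use the product theorem of Faltings~\cite{Fal} in the following qualitative form. It is contained in the corollary to the product theorem of Evertse~\cite{Ev}; see also R\'emond~\cite{Rem}. Here $h(V)$ is the projective height of the Chow form of $V$, which differs from the Faltings height by $O(\deg V)$.

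\begin{lemma}\label{lem:product}
Given $r\ge2$, $\ell_1,\ldots,\ell_r\ge1$ and $0<\varepsilon\le1$, there is a constant $C$ with the following property. Let $D_1,\ldots,D_r$ be positive integers with $D_i/D_{i+1}\ge C$, and let $R\in\Qb[T_1,\ldots,T_r]$ be non-zero, of degree at most $D_i$ in the block $T_i$ of $\ell_i$ variables. Suppose that all partial derivatives $\partial^\mu R$ with $\sum_i|\mu_i|/D_i\le\varepsilon$ vanish at an algebraic point $(x_1,\ldots,x_r)$. Then for some $i$ the point $x_i$ lies on an irreducible variety $V\subsetneq\P^{\ell_i}$ over $\Qb$ with
$$\deg V\le C,\qquad D_i\,h(V)\le C\bigl(h(R)+D_1+\dots+D_r\bigr).$$
\end{lemma}

\begin{lemma}\label{lem:zero}
Let $b$ be scaled with $r\ge2$, let $\delta>0$ be fixed, and let $W=W(\nu)\ge L_r$. Let $R\in\Qb[T]$ be a sequence of non-zero polynomials with $\deg_{T_i}R\ll W/L_i$ for all $i$ and $h(R)=o(W)$. Then for large $\nu$ there is $\mu$ with
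$$\sum_i|\mu_i|L_i\le\delta W\qquad\text{and}\qquad\partial^\mu R(t)\ne0.$$
\end{lemma}

\begin{proof}
Suppose that this fails along a subsequence. Choose a constant $C_1\ge1$ such that $D_i=\lceil C_1W/L_i\rceil\ge\deg_{T_i}R$. Then $D_iL_i\le2C_1W$ and $D_i/D_{i+1}\to\infty$, so Lemma~\ref{lem:product} applies at $t$ with $\varepsilon=\min\{1,\delta/(2C_1)\}$. Note that $D_1+\dots+D_r\ll W/L_1=o(W)$. Thus for some $i$, which we may take to be fixed, $t_i$ lies on a proper subvariety $V$ of bounded degree with $h(V)=o(L_i)$.

In the Chow form of $V$, substitute $S_jx$ for the $j$th hyperplane, where the $S_j$ are generic skew-symmetric matrices. The coefficients of the result, viewed as a polynomial in the entries of the $S_j$, are forms in $x$ of bounded degree whose common zero set is $V$. One of them is non-zero, and after scaling it has height at most $h(V)+O(1)$. It vanishes at $t_i$, contrary to Lemma~\ref{lem:nonzero}(i).
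\end{proof}

\section{Algebraic power series}

\subsection{Bounds of coefficients}
We need an easy case of Eisenstein's theorem.

\begin{lemma}\label{lem:eis}
Let $\K$ be a number field, let $G\in\K[T_1,\ldots,T_\ell,Y]$ have degree at most $D$, and let $\beta\in\K$ be a simple root of $G(0,Y)$. Let $\varphi\in\K[[T]]$ be the unique series with $\varphi(0)=\beta$ and $G(T,\varphi)=0$. There are numbers $E_v\ge1$, almost all equal to $1$, with
$$\sum_vd_v\log E_v\le C(\ell,D)\bigl(1+h(G)\bigr),$$
such that for all $v$, $u$ and $0\le j\le D$ the coefficient of $T^u$ in $\varphi^j$ has $v$-adic absolute value at most $E_v^{|u|+1}$.
\end{lemma}

\begin{proof}
After division by $G_Y(0,\beta)$, the equation $G(T,\beta+Z)=0$ becomes
$$Z=\sum_{(u,j)\ne(0,0),(0,1)}\gamma_{u,j}T^uZ^j,$$
where $h(\beta)+h(\gamma)\ll1+h(G)$. By induction on $|u|\ge1$, the coefficient $\varphi_u$ of $T^u$ in $\varphi$ is a polynomial in the $\gamma$'s of degree at most $2|u|-1$ with non-negative integer coefficients. When all the $\gamma$'s equal $1$, the solution $Z$ is analytic at the origin, so these coefficients add up to at most $C^{|u|}$, with $C\ge1$ depending only on $\ell$ and $D$.

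Put $\Gamma_v=\max\{1,|\beta|_v,|\gamma|_v\}$. For $u\ne0$ we get $|\varphi_u|_v\le\Gamma_v^{2|u|}$, up to a factor $C^{|u|}$ for archimedean $v$. So we can take $E_v=\Gamma_v^{D+2}$ for finite $v$ and $E_v=2^DC\,\Gamma_v^{D+2}$ for archimedean $v$.
\end{proof}

\subsection{Monomial substitutions}
The following lemma takes the place of Puiseux's theorem.

\begin{lemma}\label{lem:chart}
Let $E$ be an algebraically closed field of characteristic zero, let $U=(U_1,\ldots,U_\ell)$ be variables, and let $\Sigma$ be a finite subset of an algebraic closure $\Omega$ of $E(U)$. Let $\theta\in\R^\ell$ have coordinates which are linearly independent over $\Q$. Then there are a non-singular integer matrix $M$, a tuple $T\in\Omega^\ell$ and an element $\xi\in\Omega$ such that
\begin{itemize}
\item[(i)] $U=T^M$, and $M^{-1}\theta$ has positive coordinates;
\item[(ii)] $\Sigma\subset E(T,\xi)$;
\item[(iii)] the monic minimal polynomial $G$ of $\xi$ over $E(T)$ lies in $E[T][Y]$, and the roots of $G(0,Y)$ are simple and lie in $\Z$.
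\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta$ be a primitive element of $E(U,\Sigma)$ over $E(U)$ which is integral over $E[U]$, and let $\eta=\eta_1,\ldots,\eta_e$ be its conjugates. Fix a compatible system of monomials $U^u\in\Omega$, $u\in\Q^\ell$, and let $\cR$ be the ring of their finite $E$-linear combinations.

The values $\ord U^u=\langle u,\theta\rangle$ are pairwise distinct. They define a valuation on the fraction field of $\cR$, with residue field $E$ and divisible value group. Geometric series show that $\cR$ is dense in the completion. This completion is algebraically closed. Indeed, an irreducible monic polynomial of degree $q>1$ could be shifted and rescaled so that it is integral, has no term in $Y^{q-1}$, and does not reduce to $Y^q$. Its reduction would have two distinct roots, and Hensel's lemma would factor it. So we can embed $\Omega$ in the completion over $\cR$.

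By Lagrange interpolation and density, there is $I\in\cR[Y]$ with $\ord(I(\eta_j)-j)>0$ for $j=1,\ldots,e$. The polynomial $G_0=\prod_j(Y-I(\eta_j))$ has coefficients in $\cR$, and $G_0-\prod_j(Y-j)$ involves only monomials $U^u$ with $\langle u,\theta\rangle>0$.

Take for the columns of $M$ integer vectors spanning a cone which contains $\theta$ in its interior and is so narrow that $\langle u,\cdot\rangle$ is positive on the columns for each of these finitely many $u$. Multiplying $M$ by a positive integer, we can also assume that the row vector $uM$ is integral for every exponent $u$ occurring in $I$ or $G_0$. Put $T=U^{M^{-1}}$, so that $U^u=T^{uM}$, and let $\xi=I(\eta)$.

Then (i) holds. The values $I(\eta_j)$ are distinct, so $E(T,\xi)=E(T,\eta)$, which gives~(ii). Finally, $G_0\in E[T][Y]$ and $G_0(0,Y)=\prod_j(Y-j)$. Since $G$ is a monic factor of $G_0$, we obtain~(iii).
\end{proof}

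\section{A Runge-type bound on products}

\subsection{Statement}
Our main technical tool is the following lower bound for the number of places at which $\lambda$ is small.

\begin{prop}\label{prop:runge}
Let $b$ be scaled with $r\ge2$, and fix $e_1,\ldots,e_r\ge1$. Let $\K$ be a sequence of number fields of bounded degree containing $\lambda$. For $i=1,\ldots,r$, let $G_i\in\K[T_i,Y_i]$ be a sequence of polynomials of bounded degree such that
\begin{itemize}
\item[(a)] $G_i$ is absolutely irreducible and monic of degree $e_i$ in $Y_i$;
\item[(b)] $h(G_i)=o(L_i)$;
\item[(c)] $G_i(0,Y_i)$ has $e_i$ distinct roots in $\K$;
\item[(d)] $G_i(t_i,Y_i)$ has a root $x_i\in\K$.
\end{itemize}
Then for large $\nu$ the set $\cS$ of places $w$ of $\K$ with $|\lambda|_w<1$ satisfies
$$\#\cS\ge e_1\cdots e_r.$$
\end{prop}

We put $e=e_1\cdots e_r$ and assume, for a contradiction, that $\#\cS\le e-1$ along a subsequence. All estimates below are uniform in the places and the multi-indices. Note that $d_v\gg1$ for all $v$, and $-\log|\lambda|_w\gg1$ for $w\in\cS$.

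\subsection{Two expansions}
By (c), the polynomial $G_i$ has $e_i$ roots in $\K[[T_i]]$. By (b), Lemma~\ref{lem:eis} holds for all of them with numbers $E_{i,v}$ satisfying
\begin{equation}\label{eq:E}
\sum_vd_v\log E_{i,v}=o(L_i).
\end{equation}
Let $w\in\cS$. Then $\log E_{i,w}=o(L_i)$, whereas $-\log|\cdot|_w\gg L_i$ for each coordinate of $t_i$. Hence these series converge $w$-adically at $t_i(1+Z_i)$ whenever $|Z_i|_w\le1$. Their values at $t_i$ are all the roots of $G_i(t_i,Y_i)$. So one of them, say $\varphi_{i,w}$, satisfies $\varphi_{i,w}(t_i)=x_i$.

The discriminant of $G_i$ in $Y_i$ is non-zero, of bounded degree and of height $o(L_i)$. By Lemma~\ref{lem:nonzero}(i), $x_i$ is therefore a simple root. Hence there is a unique $\psi_i\in\K[[Z_i]]$ with
$$G_i\bigl(t_i(1+Z_i),\psi_i\bigr)=0,\qquad\psi_i(0)=x_i.$$
The polynomial $G_i(t_i(1+Z_i),Y_i)$ has height $O(L_i)$. Thus Lemma~\ref{lem:eis} holds for $\psi_i$ with numbers $E'_{i,v}$ satisfying
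\begin{equation}\label{eq:Eprime}
\sum_vd_v\log E'_{i,v}\le C_0L_i
\end{equation}
for some constant $C_0>0$. By uniqueness, for every $w\in\cS$,
\begin{equation}\label{eq:psi}
\psi_i(Z_i)=\varphi_{i,w}\bigl(t_i(1+Z_i)\bigr)\qquad\text{in }\K_w[[Z_i]].
\end{equation}

\subsection{The auxiliary polynomial}
For $u\in\Z_{\ge0}^\ell$ put $\omega(u)=\langle u,b\rangle$. Then $t^u=\lambda^{\omega(u)}$ and
\begin{equation}\label{eq:weight}
\sum_i|u_i|L_i\ll\omega(u),\qquad |u|\ll\omega(u)/L_1.
\end{equation}
Fix $\varepsilon>0$ with $(e-1)(1+\varepsilon)^\ell<e$, and choose $W=W(\nu)$ so large that
$$L_r+\log|\disc\K|=o(W).$$
We look for a non-zero polynomial
$$H(T,Y)=\sum_{\omega(u)\le W}\ \sum_{0\le j_i<e_i}H_{u,j}\,T^uY_1^{j_1}\cdots Y_r^{j_r}\in\K[T,Y]$$
such that, for each $w\in\cS$, the series
$$\Phi_w(T)=H\bigl(T,\varphi_{1,w}(T_1),\ldots,\varphi_{r,w}(T_r)\bigr)=\sum_u\Phi_{w,u}T^u$$
satisfies
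\begin{equation}\label{eq:vanish}
\Phi_{w,u}=0\qquad\text{whenever }\omega(u)\le(1+\varepsilon)W.
\end{equation}

Let $\Lambda$ be the volume of the simplex $\{u\in\R_{\ge0}^\ell:\omega(u)\le W\}$. Since $L_r=o(W)$, there are $J=(e+o(1))\Lambda$ unknowns, while~\eqref{eq:vanish} consists of
$$J'\le\bigl((e-1)(1+\varepsilon)^\ell+o(1)\bigr)\Lambda$$
linear equations over $\K$. Hence $J>J'$ and $J'/(J-J')\ll1$. Also $\log J\ll\log W$.

The coefficients of the equations are coefficients of monomials $T^u$ with $|u_i|\ll W/L_i$ in the products $\prod_i\varphi_{i,w}^{j_i}$. By~\eqref{eq:E}, the height of each equation is therefore at most some $h_0=o(W)$. The Bombieri--Vaaler form of Siegel's lemma (see~\cite[Section~2.9]{BG}) provides a non-zero solution of projective height at most
$$\frac{\log|\disc\K|}{2[\K:\Q]}+\frac{J'}{J-J'}\Bigl(h_0+\frac12\log J\Bigr).$$
Making one coefficient equal to $1$, we obtain $H$ with
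\begin{equation}\label{eq:hH}
h(H)=o(W).
\end{equation}

\subsection{Vanishing at the point $t$}
Put
$$\Psi(Z)=H\bigl(t(1+Z),\psi_1(Z_1),\ldots,\psi_r(Z_r)\bigr)=\sum_\mu\Psi_\mu Z^\mu\in\K[[Z]].$$

If $v\notin\cS$, then $|\lambda|_v\ge1$, and direct expansion gives
\begin{equation}\label{eq:outside}
|\Psi_\mu|_v\le\kappa_v\,|H|_v\,|\lambda|_v^W\prod_{i=1}^r(E'_{i,v})^{|\mu_i|+1}.
\end{equation}
Here $\kappa_v=1$ for finite $v$. For archimedean $v$ we can take $\kappa_v=J\max_{\omega(u)\le W}2^{|u|}$, which is $\exp(o(W))$ by~\eqref{eq:weight}.

If $w\in\cS$, then~\eqref{eq:psi} and~\eqref{eq:vanish} give, in $\K_w$,
$$\Psi_\mu=\sum_{\omega(u)>(1+\varepsilon)W}\Phi_{w,u}\binom u\mu\lambda^{\omega(u)}.$$
For these $u$, it follows from~\eqref{eq:E}, \eqref{eq:weight} and~\eqref{eq:hH} that
$$\Bigl|\Phi_{w,u}\binom u\mu\Bigr|_w\le J\,2^{|u|}\,|H|_w\prod_{i=1}^rE_{i,w}^{|u_i|+1}\le\exp\bigl(o(\omega(u))\bigr).$$
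At most $(z+1)^\ell$ vectors $u$ have $\omega(u)=z$. Hence
\begin{equation}\label{eq:inside}
|\Psi_\mu|_w\le|\lambda|_w^{(1+\varepsilon)W}\exp(o(W)).
\end{equation}

Suppose that $\Psi_\mu\ne0$. We insert~\eqref{eq:outside} and~\eqref{eq:inside} in the product formula and use~\eqref{eq:hl}, \eqref{eq:Eprime} and~\eqref{eq:hH}. This yields
$$0\le Wh(\lambda)-(1+\varepsilon)Wh(\lambda)+C_0\sum_i|\mu_i|L_i+o(W).$$
Thus, with $\delta=\varepsilon h(\lambda)/(2C_0)$ and $\nu$ large,
\begin{equation}\label{eq:index}
\Psi_\mu=0\qquad\text{whenever }\sum_i|\mu_i|L_i\le\delta W.
\end{equation}

\subsection{Concluding the proof}
The algebra $\cA=\K[T,Y]/(G_1,\ldots,G_r)$ is free over $\K[T]$, with a basis formed by the $e$ monomials $Y^j$, $0\le j_i<e_i$. By~(a), it is a tensor product of geometrically integral $\K$-algebras, and so it is a domain. Since $H\ne0$ in $\cA$, the determinant $R\in\K[T]$ of multiplication by $H$ is non-zero.

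The entries of the matrix of this map are sums of products of the coefficients of $H$ (as a polynomial in $Y$) with polynomials of bounded degree and of height $O(L_r)$. Hence
$$\deg_{T_i}R\ll W/L_i,\qquad h(R)=o(W).$$
By the Cayley--Hamilton theorem, $H$ divides $R$ in $\cA$. Substituting $T=t(1+Z)$ and $Y_i=\psi_i$, we see that $\Psi$ divides $R(t(1+Z))$ in $\K[[Z]]$. Now~\eqref{eq:index} shows that $\partial^\mu R(t)=0$ whenever $\sum_i|\mu_i|L_i\le\delta W$. This contradicts Lemma~\ref{lem:zero} and proves Proposition~\ref{prop:runge}. \qed

\section{Proof of Theorem~\ref{thm:struct}}

\subsection{Preliminary reductions}
There are only countably many families~\eqref{eq:family} satisfying~\eqref{eq:identity}, and each of them consists of solutions. If no finite collection of them contained all solutions, we could enumerate them and choose the $\nu$th solution outside the first $\nu$ families. So it is enough to show that \emph{every sequence of solutions $(k,y)$ has a subsequence lying in one such family}.

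By Lemma~\ref{lem:scales}, we may assume that
\begin{equation}\label{eq:kab}
k=a+Ab
\end{equation}
with $b$ scaled. If $r=0$, then $k$ is constant and $y$ takes finitely many values, so a family with $\ell=0$ suffices. From now on $r\ge1$.

Let $\Omega$ be an algebraic closure of $\Qb(T)$, and let $\Omega_i$ be the algebraic closure of $\Qb(T_1,\ldots,T_i)$ in $\Omega$. Thus $\Omega_0=\Qb$ and $\Omega_r=\Omega$. Let $\Sigma_r\subset\Omega$ be the set of roots of $f(\lambda^aT^A,Y)$.

\subsection{A tower of fields}
We carry out the following step for $i=r,r-1,\ldots,1$, starting from a finite set $\Sigma_i\subset\Omega_i$.

Apply Lemma~\ref{lem:chart} to $E=\Omega_{i-1}$, the variables $T_i$, the set $\Sigma_i$ and the vector $\theta_i$. It gives a matrix $M$, new variables $T_i'$ and an element $\xi_i\in\Omega_i$. Along a subsequence, $b_i$ is constant modulo $M\Z^{\ell_i}$. Thus $b_i=a_i'+Mb_i'$, where $a_i'$ is fixed and $b_i'/L_i\to M^{-1}\theta_i$. Multiplying the variables $T_i'$ by suitable non-zero algebraic numbers, which does not affect parts (ii) and (iii) of the lemma, we arrange that $T_i=\lambda^{a_i'}(T_i')^M$.

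Now replace $T_i$ and $b_i$ by $T_i'$ and $b_i'$. The sequence $b$ remains scaled, and~\eqref{eq:kab} holds with new $a$ and $A$. The fields $\Omega_j$ and the tuple $\lambda^aT^A\in\Omega^m$ do not change.

Let $G_i\in\Omega_{i-1}[T_i,Y_i]$ be the minimal polynomial of $\xi_i$, and let $e_i$ be its degree in $Y_i$. It is absolutely irreducible, because $\Omega_{i-1}$ is algebraically closed. To finish the step, choose a finite set $\Sigma_{i-1}\subset\Omega_{i-1}$ which contains the coefficients of $G_i$ and satisfies $\Sigma_i\subset\Q(\Sigma_{i-1},T_i,\xi_i)$.

After the last step, put
$$\F_0=\F(\Sigma_0),\qquad\F_i=\F_{i-1}(T_i,\xi_i),\qquad e=e_1\cdots e_r.$$
Then $\F_0$ is a number field, $\Sigma_i\subset\F_i$, and $G_i$ has coefficients in $\F_{i-1}$. The $e$ monomials
$$\xi^j=\xi_1^{j_1}\cdots\xi_r^{j_r},\qquad 0\le j_i<e_i,$$
span $\F_r$ over $\F_0(T)$.

\subsection{Specialisation}
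For each $\nu$, extend the $\Qb$-homomorphism $\Qb[T]\to\Qb$, $T\mapsto t$, to a place $\pi:\Omega\to\Qb\cup\{\infty\}$.

A fixed non-zero $z\in\Omega_i$ is a root of a polynomial over $\Qb[T_1,\ldots,T_i]$ with non-zero leading and constant coefficients. By Lemma~\ref{lem:nonzero}(ii), these coefficients do not vanish at $t$ for large $\nu$. Hence, for large $\nu$,
\begin{equation}\label{eq:spec}
\pi(z)\ne0,\infty,\qquad h(\pi(z))\ll L_i.
\end{equation}

Put $x_i=\pi(\xi_i)$ and $\K(\nu)=\F_0(x_1,\ldots,x_r)$. For large $\nu$, the polynomial $\pi(G_i)$ has coefficients in $\F_0(x_1,\ldots,x_{i-1})$. So the $e$ monomials $x^j$ span $\K(\nu)$ over $\F_0$.

The polynomials $\pi(G_i)$ satisfy conditions (a)--(d) of Proposition~\ref{prop:runge} over $\K(\nu)$. Indeed, by Noether's theorem (see~\cite[Chapter~V]{Schm}), absolute irreducibility of a polynomial of given degree is equivalent to the non-vanishing of at least one of finitely many integer polynomials in its coefficients. By~\eqref{eq:spec}, $\pi$ preserves this non-vanishing, which gives~(a). Next, $h(\pi(G_i))\ll L_{i-1}=o(L_i)$, which is~(b). Condition~(c) follows from Lemma~\ref{lem:chart}(iii), and (d) holds with the root $x_i$.

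\begin{lemma}\label{lem:degree}
For large $\nu$ we have $[\K(\nu):\F_0]=e$.
\end{lemma}

\begin{proof}
Otherwise we may assume that $[\K(\nu):\F_0]\le e-1$ for all $\nu$. Let $\sigma$ be the number of places $w$ of $\F_0$ with $|\lambda|_w<1$, and fix $q\ge2$ with $\sigma(e-1)^q<e^q$.

For each $\nu$ choose indices $\nu=\nu_1<\dots<\nu_q$ with $L_1(\nu_{j+1})\ge\nu L_r(\nu_j)$. The concatenation $(b(\nu_1),\ldots,b(\nu_q))$ is a scaled sequence with $qr$ blocks. Apply Proposition~\ref{prop:runge} to this sequence, to the $qr$ corresponding specialisations of $G_1,\ldots,G_r$, and to the compositum of $\K(\nu_1),\ldots,\K(\nu_q)$. For large $\nu$, this compositum must have at least $e^q$ places with $|\lambda|_w<1$. However, its degree over $\F_0$ is at most $(e-1)^q$, so it has at most $\sigma(e-1)^q$ such places.
\end{proof}

\subsection{Concluding the proof}
For large $\nu$, the roots of $f(\lambda^k,Y)$ are the numbers $\pi(\eta)$ with $\eta\in\Sigma_r$. Passing to a subsequence, we have $y=\pi(\eta)$ for one fixed $\eta$. Write $\eta=\sum_jR_j(T)\xi^j$ with $R_j\in\F_0(T)$. Then
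$$y=\sum_jR_j(t)\,x^j,$$
where $y$ and the $R_j(t)$ belong to $\F_0$. By Lemma~\ref{lem:degree}, the $x^j$ are linearly independent over $\F_0$. Hence $R_j(t)=0$ for $j\ne0$ and all large $\nu$, and so $R_j=0$ by Lemma~\ref{lem:nonzero}(ii).

Thus $\eta\in\F_0(T)$. Since $f$ is monic, $\eta$ is a Laurent polynomial $P(T)$, and~\eqref{eq:identity} holds. Expand the coefficients of $P$ in an $\F$-basis of $\F_0$ containing $1$. As $P(t)=y\in\F$, Lemma~\ref{lem:nonzero}(ii) shows in the same way that $P$ has coefficients in $\F$. So the subsequence lies in the family~\eqref{eq:family}. \qed

\section{Terms and values of Laurent polynomials}

\subsection{The number of terms of a power}
Lower bounds for the number of terms of a composition have been studied by Moscariello~\cite{Mos}. We need a sharp one.

\begin{lemma}\label{lem:terms}
Let $d\ge1$, and let $P\ne0$ be a complex Laurent polynomial whose Newton polytope has dimension $\ell$. Then $P^d$ has at least $\binom{\ell+d}{d}$ terms.
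\end{lemma}

\begin{proof}
After a monomial change of variables and multiplication by a monomial, we may assume that there are exactly $\ell$ variables. It is enough to show that no non-zero polynomial of degree at most $d$ vanishes on $\supp P^d$. Put $\vartheta_j=T_j\,\partial/\partial T_j$.

\emph{Step 1. Let $R$ be irreducible, with Newton polytope of full dimension $\ell\ge1$, and let $U\ne0$ be a multiple of $R^d$. Then no non-zero polynomial $\phi$ of degree $q\le d$ vanishes on $\supp U$.}

Otherwise $\phi(\vartheta)U=0$. Write $U=R^pV$, where $p\ge d$ and $R\nmid V$, and let $\phi_q$ be the top homogeneous part of $\phi$. Modulo $R^{p-q+1}$ we have
$$\phi(\vartheta)U\equiv p(p-1)\cdots(p-q+1)\,R^{p-q}\,V\,\phi_q(\vartheta_1R,\ldots,\vartheta_\ell R).$$
So $R$ divides $\phi_q(\vartheta_1R,\ldots,\vartheta_\ell R)$.

Let $\cB$ be the smooth locus of the hypersurface $R=0$ in $(\C^*)^\ell$. We have shown that the logarithmic Gauss map $(\vartheta_1R:\dots:\vartheta_\ell R):\cB\to\P^{\ell-1}$ takes values in a proper closed subset. For $\ell=1$ this is absurd. For $\ell\ge2$, it follows that every point of $\cB$ lies on an irreducible curve in $\cB$ on which this map has a constant value $(z_1:\dots:z_\ell)$. On this curve, $dR=0$ gives $\sum_jz_j\,dT_j/T_j=0$. Taking the residue at a zero of a non-constant coordinate on the smooth complete model of the curve, we find $u\in\Z^\ell\setminus\{0\}$ with $\sum_ju_jz_j=0$.

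Thus $\cB$ is covered by the countably many closed sets $\sum_ju_j\vartheta_jR=0$. Being an irreducible complex variety, it lies in one of them. Then $R$ divides $\sum_ju_j\vartheta_jR$, and comparison of Newton polytopes shows that the quotient is constant. Hence $\langle u,\cdot\rangle$ is constant on $\supp R$, a contradiction.

\emph{Step 2.} We now use induction on $\ell$, the case $\ell=0$ being trivial. Suppose that $\phi\ne0$ has degree at most $d$ and vanishes on $\supp P^d$. Let $R$ be an irreducible factor of $P$. After a monomial change of variables we have $T=(T',T'')$, where $R$ involves only the non-empty tuple $T'$ and has Newton polytope of full dimension in these variables.

Write $P^d=\sum_uU_u(T')(T'')^u$. Each $U_u$ is divisible by $R^d$. By Step~1, $\phi(\cdot,u)$ vanishes identically whenever $U_u\ne0$. So any non-zero coefficient $\phi_0$ of $\phi$, viewed as a polynomial in the first group of variables, vanishes at all these $u$. For generic $z$, the Newton polytope of $P(z,T'')$ is the projection of that of $P$, and so has full dimension. Since $\phi_0$ vanishes on $\supp P(z,T'')^d$, this contradicts the induction hypothesis.
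\end{proof}

\subsection{Counting integer values}

\begin{lemma}\label{lem:count}
Let $P$ be a Laurent polynomial in $\rho$ variables over a number field $\F$, and let $\lambda\in\F^*$ not be a root of unity. Then $O((\log N)^\rho)$ integers $n\le N$ have the form $P(\lambda^b)$ with $b\in\Z^\rho$.
\end{lemma}

\begin{proof}
We use induction on $\rho$, the case $\rho=0$ being trivial. We may assume that $\supp P$ spans $\R^\rho$, since otherwise a unimodular change of variables removes one variable. Fix a large $\Delta$.

The vectors $b$ with $|\langle u-u',b\rangle|<\Delta$ for some distinct $u,u'\in\supp P$ lie in finitely many cosets of subgroups of rank $\rho-1$. The induction hypothesis applies on each of them.

For the other $b$, choose places $v$ and $w$ with $|\lambda|_v>1>|\lambda|_w$. The term of $P(\lambda^b)$ with the largest exponent dominates at $v$, and the one with the smallest exponent dominates at $w$. Since $|n|_v,|n|_w\le N$, we get $\langle u,b\rangle\ll\log N$ for all $u\in\supp P$. Hence $|b|\ll\log N$.
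\end{proof}

A subset of $\Z^\ell$ is called \emph{definable} if it is first-order definable in Presburger arithmetic $(\Z,+,<)$. We use the following known fact (see Woods~\cite{Woo}). If a definable subset of $\Z^\ell\times\Z$ has a finite fibre over every $K\ge0$, then the cardinality of this fibre is a quasi-polynomial in $K$ for large $K$.

\begin{lemma}\label{lem:pres}
Let $g\ge2$ be an integer. For $j=1,\ldots,J$, let $P_j$ be a Laurent polynomial in $\ell_j$ variables over $\Q$, and let $\cB_j\subseteq\Z^{\ell_j}$ be definable. Let $\cN$ be the set of positive integers of the form $P_j(g^b)$ with $b\in\cB_j$. If $\cN\ne\emptyset$, then for some $\kappa>0$ and some integer $\rho\ge0$,
$$\#(\cN\cap[1,N])=\kappa(\log N)^\rho+O\bigl((\log N)^{\rho-1}\bigr).$$
\end{lemma}

\begin{proof}
We first show that, for fixed $a_1,\ldots,a_q\in\Q$, the conditions
$$\sum_ia_ig^{k_i}>0\qquad\text{and}\qquad\sum_ia_ig^{k_i}\in\Z$$
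on $k\in\Z^q$ are definable. We use induction on $q$, so we may assume that all $a_i\ne0$. Fix a large $\Delta$. If two exponents differ by less than $\Delta$, then two terms merge in one of finitely many ways, and the induction hypothesis applies. Otherwise the sign of the sum is that of the term with the largest exponent, and for each prime $p\mid g$ the $p$-adic order of the sum is that of the term with the smallest exponent. Integrality at the primes $p\nmid g$ depends only on the residues of the $k_i$ modulo a fixed integer. This proves the claim.

Consequently, the conditions that $P_j(g^b)$ is a positive integer, that $P_j(g^b)=P_{j'}(g^{b'})$, and that $P_j(g^b)\le g^K$ are all definable. Represent each element of $\cN$ by the least possible pair $(j,b)$, ordering pairs by $j$, then by $|b|$, and then lexicographically. The set of representatives is definable. Hence $\#(\cN\cap[1,g^K])$ is a quasi-polynomial in $K$ for large $K$. As it is non-decreasing, all its constituent polynomials have the same leading term. Taking $K=\lfloor\log N/\log g\rfloor$ and the next integer, we obtain the result.
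\end{proof}

\section{Proofs of Theorems~\ref{thm:bound} and~\ref{thm:asym} and of Corollary~\ref{cor:digits}}

\subsection{Proof of Theorem~\ref{thm:bound}}
Let $\alpha$ be the leading coefficient of $Q$. The $\Q$-algebra generated by the coefficients of $Q$, the $c_i$, $\alpha^{-1}$ and $\lambda^{\pm1}$ admits a homomorphism to $\Qb$. It preserves the degree of $Q$ and every solution of~\eqref{eq:Q}. So we may assume that all the data lie in a number field $\F$. If $\lambda$ is a root of unity, then only finitely many $n$ occur.

Otherwise we apply Theorem~\ref{thm:struct} to $f=\alpha^{-1}(Q(Y)-\sum_ic_iX_i)$. It shows that each $n$ to be counted equals $P(\lambda^b)$ for one of finitely many Laurent polynomials $P$, for each of which $Q(P)$ has at most $m$ terms. After a unimodular change of variables, $P$ involves only $\rho$ variables and $\supp P$ spans $\R^\rho$. By Lemma~\ref{lem:count}, it remains to prove that $\rho\le s(m,d)$. We may assume that $\rho\ge1$.

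The convex hull of $\supp P\cup\{0\}$ has a facet which does not contain $0$. Thus there is a linear form $\tau$ such that $\tau\le1$ on $\supp P$, and the sum $P_0$ of the terms of $P$ with $\tau=1$ has Newton polytope of dimension $\rho-1$. The terms of $Q(P)$ with $\tau=d$ are exactly those of $\alpha P_0^d$. By Lemma~\ref{lem:terms},
$$m\ge\binom{\rho-1+d}{d},$$
that is, $\rho\le s(m,d)$.

For the converse we use the construction of~\cite{GOSS1,GOSS2}. Let $s=s(m,d)$. There are $\gg(\log N)^s$ distinct integers
$$n=m(g^{h_1}+\dots+g^{h_s})\le N,\qquad0\le h_1<\dots<h_s.$$
The multinomial expansion of $n^d$ has $\binom{s+d-1}d\le m$ terms, whose coefficients are fixed integers not smaller than $m$. Splitting one coefficient into positive integer summands, we obtain exactly $m$ terms. \qed

\subsection{Proof of Theorem~\ref{thm:asym}}
Given a solution of~\eqref{eq:ineq}, put
$$I=\{i:k_i\ge0\},\qquad\beta=Q(n)-\sum_{i\in I}c_ig^{k_i}.$$
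The rational number $\beta$ has bounded denominator and $|\beta|\le B+\sum_i|c_i|$, so only finitely many pairs $(I,\beta)$ arise. Conversely, for such a pair, any solution of
\begin{equation}\label{eq:shift}
Q(n)-\beta=\sum_{i\in I}c_ig^{k_i}
\end{equation}
extends to a solution of~\eqref{eq:ineq}: keep the exponents $k_i$, $i\notin I$, of a solution from which the pair arose.

Hence~\eqref{eq:ineq} is solvable for $n$ if and only if one of finitely many equations~\eqref{eq:shift} is. Theorem~\ref{thm:struct} with $\F=\Q$ and Lemma~\ref{lem:pres} give the asymptotic formula, and Theorem~\ref{thm:bound} gives $\rho\le s(m,d)$. \qed

\subsection{Proof of Corollary~\ref{cor:digits}}
The square $n^2$ has at most $m$ non-zero digits if and only if~\eqref{eq:sq} holds with $c_i\in\{0,\ldots,g-1\}$ and $0\le k_1<\dots<k_m$. On each family~\eqref{eq:family}, these inequalities are a definable condition on $b$. So Theorem~\ref{thm:struct} and Lemma~\ref{lem:pres} give an asymptotic formula, whose exponent is at most $s$ by Theorem~\ref{thm:bound}.

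On the other hand, there are $\gg K^s$ tuples $0\le h_1<\dots<h_s<K/2-1$ for which the sums $h_i+h_j$, $i\le j$, differ pairwise by at least $2$. For these, $(g^{h_1}+\dots+g^{h_s})^2$ is less than $g^K$ and has $s(s+1)/2\le m$ non-zero digits. Hence the exponent equals $s$.

Finally, in each of the finitely many families, $P^2$ has coefficients in $\Z[1/g]$. By Gauss's lemma, so does $P$. Thus $n$ is a sum of $O(1)$ terms $\pm g^k$ with $k\in\Z$. The terms with $k<0$ add up to a bounded integer, which is a sum of $O(1)$ terms $\pm1$. \qed

\section{Comments}

Our constants are not effective, because the proof of Lemma~\ref{lem:degree} plays several hypothetical solutions of very different sizes against each other, as in the theorems of Thue, Siegel and Roth. In contrast, the bound $O((\log N)^m)$ of~\cite{GOSS2} is effective.

That bound also holds for the inequality~\eqref{eq:ineq} with arbitrary complex coefficients and base. We treat equalities with complex data and inequalities with rational data, and we do not know whether the exponent $s(m,d)$ is valid for inequalities with complex data.

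The proof of Proposition~\ref{prop:runge} depends on having a single base: at any given place, either all the coordinates of $t$ are small or none is. So our method does not cover sums of powers of multiplicatively independent bases, or sums of arbitrary $S$-units, for which the Lang--Vojta conjecture predicts a similar description of the solutions.

\begin{thebibliography}{99}

\bibitem{AJKKPS} K. Aloui, D. Jamet, H. Kaneko, S. Kopecki, P. Popoli and T. Stoll, `On the binary digits of $n$ and $n^2$', arXiv:2203.05451.

\bibitem{BBM} M. A. Bennett, Y. Bugeaud and M. Mignotte, `Perfect powers with few binary digits and related problems, II', \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{153} (2012), 525--540.

\bibitem{Bom} E. Bombieri, `On Weil's ``th\'eor\`eme de d\'ecomposition''\,', \emph{Amer. J. Math.} \textbf{105} (1983), 295--308.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

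\bibitem{CGSZ} P. Corvaja, D. Ghioca, T. Scanlon and U. Zannier, `The dynamical Mordell--Lang conjecture for endomorphisms of semiabelian varieties defined over fields of positive characteristic', \emph{J. Inst. Math. Jussieu} \textbf{20} (2021), 669--698.

\bibitem{CZ05} P. Corvaja and U. Zannier, `$S$-unit points on analytic hypersurfaces', \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{38} (2005), 76--92.

\bibitem{CZ13} P. Corvaja and U. Zannier, `Finiteness of odd perfect powers with four nonzero binary digits', \emph{Ann. Inst. Fourier} \textbf{63} (2013), 715--731.

\bibitem{DNR} Darsana N, P. S. Nair and S. S. Rout, `Perfect powers with few digits and $S$-unit coefficients', arXiv:2610.08310.

\bibitem{Deb} P. D\`ebes, `On the irreducibility of the polynomials $P(t^m,Y)$', \emph{J. Number Theory} \textbf{42} (1992), 141--157.

\bibitem{Ev} J.-H. Evertse, `An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma', \emph{Acta Arith.} \textbf{73} (1995), 215--248.

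\bibitem{Fal} G. Faltings, `Diophantine approximation on abelian varieties', \emph{Ann. of Math.} \textbf{133} (1991), 549--576.

\bibitem{FMZ} C. Fuchs, V. Mantova and U. Zannier, `On fewnomials, integral points and a toric version of Bertini's theorem', \emph{J. Amer. Math. Soc.} \textbf{31} (2018), 107--134.

\bibitem{GOSS1} D. Ghioca, A. Ostafe, S. Saleh and I. E. Shparlinski, `A sparsity result for the Dynamical Mordell--Lang Conjecture in positive characteristic', arXiv:2012.13711.

\bibitem{GOSS2} D. Ghioca, A. Ostafe, S. Saleh and I. E. Shparlinski, `On sparsity of representations of polynomials as linear combinations of exponential functions', arXiv:2102.01949.

\bibitem{Len} H. W. Lenstra, Jr., `Finding small degree factors of lacunary polynomials', \emph{Number theory in progress}, vol.~1, de Gruyter, 1999, 267--276.

\bibitem{Lev} A. Levin, `Variations on a theme of Runge: effective determination of integral points on certain varieties', \emph{J. Th\'eor. Nombres Bordeaux} \textbf{20} (2008), 385--417.

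\bibitem{Mos} A. Moscariello, `Lacunary polynomial compositions', arXiv:2104.11704.

\bibitem{Rem} G. R\'emond, `Sur le th\'eor\`eme du produit', \emph{J. Th\'eor. Nombres Bordeaux} \textbf{13} (2001), 287--302.

\bibitem{Schi} A. Schinzel, `On the number of terms of a power of a polynomial', \emph{Acta Arith.} \textbf{49} (1987), 55--70.

\bibitem{Schm} W. M. Schmidt, \emph{Equations over finite fields: an elementary approach}, Lecture Notes in Math., vol.~536, Springer, 1976.

\bibitem{WX} J. T.-Y. Wang and Z. Xiao, `Families of unit equations and exponential Diophantine problems via integral points', arXiv:2604.26497.

\bibitem{Woo} K. Woods, `Presburger arithmetic, rational generating functions, and quasi-polynomials', \emph{J. Symb. Log.} \textbf{80} (2015), 433--449.

\bibitem{Zan} U. Zannier, `On composite lacunary polynomials and the proof of a conjecture of Schinzel', \emph{Invent. Math.} \textbf{174} (2008), 127--138.

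\end{thebibliography}

\end{document}
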